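# Universality at the origin for Gaussian matrix pencils

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A=\sum A_ix_i$ be a full Hermitian matrix pencil and let $H_N=\sum A_i\otimes X_i$, where the $X_i$ are independent $N\times N$ GUE matrices. We determine the joint limit law of the eigenvalues of $H_N$ nearest to zero, with no further assumption on $A$. These eigenvalues have size $N^{-(\ell+1)/2}$, where $\ell$ is the Loewy length of the pencil. Their rescaled reciprocals converge to the spectrum of an explicit Hilbert–Schmidt operator built from independent sine processes, Bessel processes and infinite GUE matrices. The same holds for the singular values of non-Hermitian pencils.

The algebraic part of the proof is a rigid normal form for full pencils. The analytic part uses a quantitative capacity inequality to control all approximate null vectors of a doubly stochastic pencil. This lets us replace the correlated blocks of $H_N$ by blocks with independent Gaussian components.

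## §1 Introduction

Fix Hermitian matrices $A_1,\dots,A_r\in M_n(\mathbb C)$, and take independent $N\times N$ GUE matrices $X_1,\dots,X_r$ with entries of variance $1/N$. Evaluating the pencil $A=\sum A_ix_i$ gives the random matrix
$$H_N=A(X)=\sum_{i=1}^r A_i\otimes X_i .$$
Its empirical spectral distribution converges to the law of the matrix semicircle $S=\sum A_i\otimes s_i$. The origin is the only point where this law can have an atom or an unbounded density. We ask how the individual eigenvalues of $H_N$ behave there.

The law of $S$ has no atom exactly when $A$ is full [MSY]. Kargin [K1] proved that $S$ is non-singular at $0$ exactly when $A$ is LR-semisimple, and asked how the pencil governs the singularity in the remaining cases. We answer the corresponding question for individual eigenvalues, for every full pencil.

Up to left–right equivalence, a full pencil is block upper triangular with LR-semisimple diagonal blocks. The least possible number of such blocks is its **Loewy length** $\ell$.

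**Main Result.**

**Theorem (A).** *Let $A$ be a full Hermitian pencil of Loewy length $\ell$, and let $\lambda_j$ be the eigenvalues of $H_N$. The random operator $\mathbf K_A$ of Definition 3.4 is almost surely self-adjoint, Hilbert–Schmidt and of infinite rank. If $\kappa_j$ are its nonzero eigenvalues, then*
$$\sum_j\delta_{N^{(\ell+1)/2}\lambda_j}\ \longrightarrow\ \sum_j\delta_{1/\kappa_j}$$
*in distribution, for the vague topology. For a full pencil that is not Hermitian, the same convergence holds with singular values in place of eigenvalues. In both cases,*
$$N^{-(\ell+1)/2}\,\|H_N^{-1}\|\ \longrightarrow\ \|\mathbf K_A\|\in(0,\infty)\qquad\text{in distribution.}$$

The operator $\mathbf K_A$ is a finite sum, with deterministic matrix coefficients, of products
$$\Lambda_{a_1}^{-1}\,\Gamma_1\,\Lambda_{a_2}^{-1}\,\Gamma_2\cdots\Gamma_{\ell-1}\,\Lambda_{a_\ell}^{-1}.$$
There is one diagonal matrix $\Lambda_a$ for each unsplittable factor of $A$, up to equivalence and adjoint. Its entries form a sine process if the factor is equivalent to its adjoint, and a Bessel process otherwise. The $\Gamma_h$ are infinite Gaussian matrices. The different processes are independent of each other and of the Gaussian matrices, although all blocks of $H_N$ may be made from the same few matrices $X_i$.

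**The non-singular case.**

**Theorem (B).** *For a full Hermitian pencil, $N^{-1}\|H_N^{-1}\|$ is tight if and only if $A$ is LR-semisimple. In that case the points $N\lambda_j$ converge to a finite union of dilates of independent sine processes and symmetrized Bessel processes, where one process may occur with several dilation factors. If $A$ is unsplittable, the limit is the sine process of intensity $\frac1\pi\operatorname{Tr}C$, where $C\succ0$ solves $\sum A_iCA_i=C^{-1}$.*

**Hierarchy.** Each class of pencils in [K1] thus has a microscopic counterpart:
$$\underbrace{\text{unsplittable}}_{\text{one sine process}}\ \Longrightarrow\ \underbrace{\text{LR-semisimple}}_{\text{sine and Bessel, scale }N^{-1}}\ \Longrightarrow\ \underbrace{\text{full}}_{\mathbf K_A,\ \text{scale }N^{-(\ell+1)/2}}$$

**Earlier work.** For block matrices with independent entries, Krüger and Renfrew [KR] found the exponent of the density at the origin; see also [Ko]. They conjectured that the condition number grows with exponent $(\ell+1)/2$, where $\ell$ counts the blocks in a longest chain of the zero pattern. In the Gaussian case, Ebke and Krüger [EK] obtained the microscopic one-point function for at most three block rows. For pencils in two variables, the singularities of the limiting density are classified in [K2]. Theorem A gives the whole point process and allows any number of blocks, with arbitrary linear relations among them.

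For dependent blocks, the known fine results concern regular energies. Krüger and Nemish [KN] prove a mesoscopic central limit theorem under a flatness condition. Guionnet, Huang and Wang [GHW] prove bulk universality for noncomposite polynomials in Wigner matrices outside a finite set of energies. We work at a prescribed energy, where the pencil may be reducible and the density infinite. Unlike [GHW], we treat only complex Gaussian matrices.

**Strategy of proof.** There are three steps.

**Algebraic (§3).** We write $A\sim_{LR}L+D$. Here $L$ is a direct sum of doubly stochastic unsplittable pencils, and $D$ is strictly triangular and orthogonal to the orbit of $L$. This is an elementary version of the local quiver construction [LP].

**Analytic (§4).** We show that the small eigenvalues keep their limit law when $D$ is evaluated at an independent copy of $X$ and a small GUE or Ginibre matrix is added to each factor of $L$. The input is a bound of eigenstate thermalization type, as in [CES], which we derive from the capacity inequality by a volume argument. The idea that such bounds can compensate for missing randomness appears in [BEYY] and [GHW].

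**Probabilistic (§5).** The diagonal blocks of the new model are determinantal and are handled by the method of Johansson [J] and Ben Arous and Péché [BP]. The inverse of the whole model is then a finite sum of Gaussian polynomials.

**Organization.** Section 2 fixes notation and recalls the facts about pencils that we need. Sections 3–5 carry out the three steps, and Section 6 lists open questions. The appendix contains two computations with classical Gaussian ensembles.

## §2 Definitions and structural results

### §2.1 Notation

We write $\operatorname{Tr}$ for the trace, $\operatorname{Tr}_N$ for the partial trace over $\mathbb C^N$, and $\|\cdot\|_2$ for the unnormalized Hilbert–Schmidt norm. A matrix $M$ of fixed size is identified with $M\otimes I_N$, and $X_i$ with $I\otimes X_i$. For $v\in\mathbb C^n\otimes\mathbb C^N$ and $w\in\mathbb C^{n'}\otimes\mathbb C^N$, the **Gram matrix** is
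$$[v,w]=\operatorname{Tr}_N|v\rangle\langle w|\in M_{n\times n'}(\mathbb C).$$
If $v,w$ are viewed as matrices with $N$ columns, then $[v,w]=vw^*$ and $(M\otimes X)v=MvX^{T}$.

An event holds **with overwhelming probability** if its complement has probability $O(N^{-k})$ for every $k$. We write $Y\prec Y'$ if $|Y|\le(\log N)^CY'$ with overwhelming probability.

The **standard sine process** is the determinantal process on $\mathbb R$ with kernel $\frac{\sin(x-y)}{\pi(x-y)}$. The **standard Bessel process** consists of the square roots of the points of the determinantal process on $(0,\infty)$ with kernel
$$\int_0^1J_0(2\sqrt{ux})\,J_0(2\sqrt{uy})\,du .$$

### §2.2 Matrix pencils

We use the terminology of [K1]. Pencils are **LR-equivalent** if they differ by invertible constant factors on the left and on the right. Consider pairs of subspaces with $A_i\mathcal R\subseteq\mathcal L$ for all $i$.

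- $A$ is **full** if $\dim\mathcal R\le\dim\mathcal L$ for every such pair.
- A nonzero $A$ is **unsplittable** if no such pair has $0<\dim\mathcal R=\dim\mathcal L<n$. Unsplittable pencils are full.
- $A$ is **LR-semisimple** if it is LR-equivalent to a direct sum of unsplittable pencils.
- $A$ is **doubly stochastic (DS)** if $\sum A_iA_i^*=\sum A_i^*A_i=I$.

Splitting a full pencil produces two full diagonal blocks, so by induction the Loewy length is finite. We put $A^*=\sum A_i^*x_i$. The **covariance map** of a Hermitian pencil is $\eta(Y)=\sum A_iYA_i$.

We use two scaling theorems. Every unsplittable pencil is LR-equivalent to a DS pencil [G]. If $A$ is unsplittable and Hermitian, there is a unique $C\succ0$ with $\eta(C)=C^{-1}$, and $C^{1/2}AC^{1/2}$ is DS [K1, §3.2].

**Lemma 2.1.** *Let $L,L'$ be square pencils.*

(i) *Suppose both are unsplittable and $LY=Y'L'$ for constant matrices $Y,Y'$. Then $Y,Y'$ are both zero or both invertible. If $L=L'$, then $Y=Y'$ is scalar.*

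(ii) *Suppose both are DS, and put $Y'=\sum L_iYL_i'^*$. Then*
$$\sum_i\|L_iY-Y'L_i'\|_2^2=\|Y\|_2^2-\|Y'\|_2^2 .$$

*Proof.* (i) We have $L_i(\operatorname{ran}Y)\subseteq\operatorname{ran}Y'$ and $L_i'(\ker Y)\subseteq\ker Y'$. Fullness of both pencils gives $\operatorname{rank}Y=\operatorname{rank}Y'$, and unsplittability gives the dichotomy. If $L=L'$, apply it to $(Y-c,Y'-c)$ with $c$ an eigenvalue of $Y$. For (ii), expand the square. $\square$

Suppose $L$ is unsplittable and $L^*=PLQ$. Then $L=Q^*PLQP^*$, so $Q^*P=c$ is scalar and $(LQ)^*=c\,LQ$. Hence $|c|=1$ and $\sqrt c\,LQ$ is Hermitian.

We can therefore fix a DS representative $L_a$, of size $n_a$, for every equivalence class $a$ of unsplittable pencils, in such a way that
$$L_{\bar a}=L_a^* ,$$
where $\bar a$ is the adjoint class. We call $a$ a **type**. If $a=\bar a$, then $L_a$ is Hermitian.

## §3 The algebraic normal form

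### §3.1 Existence and rigidity

For types $a,b$, let $\mathcal E_{ab}$ be the space of $n_a\times n_b$ pencils $D=\sum D_ix_i$ such that
$$\sum_iL_{a,i}^*D_i=0,\qquad\sum_iD_iL_{b,i}^*=0. \tag{3.1}$$
This is the orthogonal complement of $\{L_aY+Y'L_b\}$ for the inner product
$$\langle D,D'\rangle=\frac1{n_an_b}\sum_i\operatorname{Tr}(D_iD_i'^*).$$
The adjoint maps $\mathcal E_{ab}$ onto $\mathcal E_{\bar b\bar a}$.

A pencil $B=L+D$ is **in normal form** if its blocks are indexed by $p=1,\dots,k$, each with a type $a(p)$ and an integer level $\operatorname{lev}(p)$, and
$$L=\bigoplus_pL_{a(p)},\qquad D_{pq}\in\mathcal E_{a(p)a(q)},\qquad D_{pq}=0\ \text{ unless }\operatorname{lev}(p)<\operatorname{lev}(q).$$

**Lemma 3.1 (Existence).** *A full pencil of Loewy length $\ell$ can be written as $A=P_1BP_2$, with $P_1,P_2$ invertible and $B$ in normal form with levels $1,\dots,\ell$.*

*Proof.* Start from a triangular form with $\ell$ LR-semisimple diagonal blocks, and write each as a direct sum of pencils $L_a$. Let $Y,Y'$ be supported on the blocks with $\operatorname{lev}(q)-\operatorname{lev}(p)=h$. Multiplying by $I-Y'$ on the left and $I-Y$ on the right subtracts $L_{a(p)}Y_{pq}+Y'_{pq}L_{a(q)}$ from these blocks. It does not change blocks with smaller level difference. We can thus achieve (3.1) for $h=1,2,\dots$ in turn. $\square$

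**Lemma 3.2 (Rigidity).** *Let $B=L+D$ and $B'=L'+D'$ be in normal form, and suppose $BY=Y'B'$. Then $Y=Y'$, every block $Y_{pq}$ is scalar, and $Y_{pq}=0$ when $a(p)\ne a'(q)$. In particular, $LY=YL'$ and $DY=YD'$.*

*Proof.* We use induction on $\operatorname{lev}'(q)-\operatorname{lev}(p)$. The $(p,q)$ block of the equation is
$$L_{a(p)}Y_{pq}-Y'_{pq}L_{a'(q)}=\sum_{q'}Y'_{pq'}D'_{q'q}-\sum_{p'}D_{pp'}Y_{p'q}.$$
The induction hypothesis applies to every block of $Y,Y'$ that contributes on the right. So the right side lies in $\mathcal E_{a(p)a'(q)}$, while the left side is orthogonal to that space. Both vanish, and Lemma 2.1(i) applies. $\square$

Fix a normal form of $A$, and let $\mathcal T$ consist of its types and their adjoints. Put $\mathcal E=\bigoplus_{a,b\in\mathcal T}\mathcal E_{ab}$. Choose an orthonormal basis $(D_\alpha)$ of $\mathcal E$ adapted to this sum, and define $k\times k$ matrices $\phi_\alpha$ by $D_{pq}=\sum_\alpha(\phi_\alpha)_{pq}D_\alpha$.

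**Lemma 3.3.** *The Loewy length of $A$ is the least $h$ such that every product of $h$ of the matrices $\phi_\alpha$ vanishes.*

*Proof.* By Lemma 3.2, the matrices $\phi_\alpha$ of two normal forms are simultaneously conjugate. By Lemma 3.1, products of length $\ell$ therefore vanish.

Conversely, suppose that products of length $h$ vanish. Let $F_j\subseteq\mathbb C^k$ be spanned by the ranges of the products of length $j$. These spaces are graded by type, $F_0=\mathbb C^k$, $F_h=0$, and $\phi_\alpha F_j\subseteq F_{j+1}$. An adapted basis within each type gives a normal form with $h$ levels. $\square$

### §3.2 The limit operator

We introduce the following independent random objects.

* For each pair $\{a,\bar a\}\subseteq\mathcal T$, take a standard sine process if $a=\bar a$, and a standard Bessel process otherwise. Divide its points by $n_a$ and list them by increasing modulus as $\xi_{a,j}=\xi_{\bar a,j}$, $j\ge1$.
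* Take an orthonormal basis $(F_\beta)$ of $\mathcal E$ with $F_\beta^*=F_\beta$, and independent infinite GUE matrices $\mathbf X_\beta$ with entries of variance $1$. Put $\Gamma(D)=\sum_\beta\langle D,F_\beta\rangle\mathbf X_\beta$.

The centered Gaussian family $\Gamma$ is characterized by
$$\Gamma(D^*)=\Gamma(D)^*,\qquad\mathbb E\,\Gamma(D)_{jl}\overline{\Gamma(D')_{j'l'}}=\delta_{jj'}\delta_{ll'}\langle D,D'\rangle. \tag{3.2}$$

Let $\mathcal H$ be a Hilbert space with orthonormal basis $e_{a,j,s}$, where $a\in\mathcal T$, $j\ge1$ and $1\le s\le n_a$. Put
$$v_{a,j}=n_a^{-1/2}\sum_se_s\otimes e_{a,j,s}\in\mathbb C^{n_a}\otimes\mathcal H,\qquad\text{so that}\quad[v_{a,j},v_{b,l}]=\delta_{ab}\delta_{jl}\,I/n_a .$$
Define block matrices $\Theta^\rho$ and $\boldsymbol\Gamma$ by
$$\Theta^\rho=\bigoplus_p\ \sum_{j:\,|\xi_{a(p),j}|\le\rho}\frac{|v_{a(p),j}\rangle\langle v_{\overline{a(p)},j}|}{\xi_{a(p),j}},\qquad\boldsymbol\Gamma_{pq}=\sum_{j,l}\Gamma(D_{pq})_{jl}\,|v_{\overline{a(p)},j}\rangle\langle v_{a(q),l}| .$$
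The second sum is formal, but only finitely many of its terms enter the product below.

**Definition 3.4.** For $A=P_1BP_2$ as in Lemma 3.1, the operator $\mathbf K_A$ on $\mathbb C^n\otimes\mathcal H$ is
$$\mathbf K_A=\lim_{\rho\to\infty}\mathbf K^\rho,\qquad\mathbf K^\rho=(-1)^{\ell-1}P_2^{-1}\,\Theta^\rho(\boldsymbol\Gamma\Theta^\rho)^{\ell-1}P_1^{-1}.$$
Proposition 5.2 shows that the limit exists in probability, in Hilbert–Schmidt norm.

**Example 3.5.** Let $\Lambda$ be the diagonal matrix of a standard sine process, and let $\mathbf X$ be an independent infinite GUE matrix.

(a) Let $J$ be a nilpotent Jordan block of size $\ell$. Reversing the rows of $x_1I+x_2J$ gives a Hermitian pencil of Loewy length $\ell$. Apart from a zero summand, $\mathbf K_A$ has the law of $\Lambda^{-1}(\mathbf X\Lambda^{-1})^{\ell-1}$. The case $\ell=2$ is the singular example of [K1].

(b) Let $\sigma_i$ be the Pauli matrices, and put
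$$L=3^{-1/2}(\sigma_1x_1+\sigma_2x_2+\sigma_3x_3),\qquad D=\sigma_1x_1-\sigma_2x_2,\qquad A=\begin{pmatrix}0&L\\L&D\end{pmatrix}.$$
Then $L$ is DS and unsplittable, (3.1) holds, and $\langle D,D\rangle=1$. The limit operator is $4\Lambda^{-1}\mathbf X\Lambda^{-1}$. Here $D(X)$ is a deterministic function of $L(X)$, yet $\mathbf X$ is independent of $\Lambda$.

### §3.3 The comparison model

From now on $t=N^{-1/10}$. For each pair $\{a,\bar a\}\subseteq\mathcal T$, let $W_a=W_{\bar a}^*$ be a matrix of size $n_aN$ with entries of variance $1/(n_aN)$. It is GUE if $a=\bar a$ and complex Ginibre otherwise. Let $X'$ be a copy of $X$, and take all these families independent. Set
$$\widetilde L_a=\sqrt{1-t}\,L_a(X)+\sqrt t\,W_a,\qquad\widetilde L=\bigoplus_p\widetilde L_{a(p)},\qquad\widetilde H_N=P_1\big(\widetilde L+D(X')\big)P_2 .$$

**Lemma 3.6.** *If $A$ is Hermitian, so is $\widetilde H_N$.*

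*Proof.* The pencil $B^*$ is in normal form, with adjoint types and reversed levels. The equation $A=A^*$ reads $BY=Y'B^*$, where $Y=P_2(P_1^*)^{-1}$ and $Y'=P_1^{-1}P_2^*$. By Lemma 3.2, $Y=Y'$ has scalar blocks, supported where $a(p)=\overline{a(q)}$, and $DY=YD^*$. Since $\widetilde L_{\bar a}=\widetilde L_a^*$, also $\widetilde LY=Y\widetilde L^*$. Adding the two identities proves the claim. $\square$

## §4 The analytic estimates

Fix $\gamma>0$ and a subspace $\mathcal V\subseteq M_m(\mathbb C)$ closed under adjoints. Write $Y^\perp$ for the component of $Y$ orthogonal to $\mathcal V$. Call a Hermitian DS pencil $\mathbf L$ of size $m$ **admissible** if its covariance map satisfies
$$\eta(\mathcal V)\subseteq\mathcal V,\qquad\|\eta(Y)\|_2\le(1-\gamma)\|Y\|_2\quad\text{for }Y\perp\mathcal V.$$
The map $\eta$ is self-adjoint, so it preserves $\mathcal V^\perp$. It is a contraction by Lemma 2.1(ii).

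In §§4.1–4.3, $\mathbf L$ is admissible and we write $\mathbf L$ also for $\mathbf L(X)$. The letter $E$ denotes a Hermitian matrix with $E\perp\mathcal V$ and $\|E\|_2=1$. Constants depend on $\mathbf L$ only through $m$, $\gamma$ and the number of variables.

### §4.1 Two determinant bounds

Let $\mathcal S_\delta$ be the random set of $v\in\mathbb C^m\otimes\mathbb C^N$ with
$$\omega(v):=\max\Big(\big\|[v,v]^\perp\big\|_2,\ \max_i\big\|[X_iv,v]\big\|_2\Big)\ \ge\ \delta\|v\|^2 .$$

**Lemma 4.1.** *For $y\ge1/N$, $s\in\mathbb C$ and $\delta\ge0$,*
$$\mathbb E\,|\det(\mathbf L+sE+iy)|^2\le N^Ce^{-mN+CN(y+|s|^2)}, \tag{4.1}$$
$$\mathbb E\int_{\mathcal S_\delta}e^{-\|\mathbf Lv\|^2-y^2\|v\|^2}\,\frac{dv}{\pi^{mN}}\le N^Ce^{mN-cN\delta^2}. \tag{4.2}$$

*Proof.* For (4.1), apply Lemma A.1 to the pencil $\mathbf L\oplus\mathbf L$ with $Z=(sE+iy)\oplus(\bar sE-iy)$. Let $\eta$ and $\perp$ act on each of the four blocks of $U\in U(2m)$. Then
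$$|\operatorname{Tr}U\eta(U)|\le2m-\gamma\|U^\perp\|_2^2,\qquad|\operatorname{Tr}ZU|\le2my+2|s|\,\|U^\perp\|_2 .$$
The integrand is therefore at most $e^{N(m+2my+2|s|^2/\gamma)}$ in modulus. By Stirling's formula, the prefactor is at most $N^Ce^{-2mN}$.

For (4.2), we first sharpen the capacity inequality $\det\eta(Q)\ge\det Q$. Let $Q\succ0$ and $\tau=\operatorname{Tr}Q$. The function $\log x+x^2/(2\tau^2)$ is concave on $(0,\tau]$. Since $\eta$ is doubly stochastic, the spectrum of $\eta(Q)$ is majorized by that of $Q$. Hence
$$\log\frac{\det\eta(Q)}{\det Q}\ \ge\ \frac{\|Q\|_2^2-\|\eta(Q)\|_2^2}{2\tau^2}\ \ge\ \frac{\gamma\|Q^\perp\|_2^2}{2\tau^2}. \tag{4.3}$$

Now fix $v$ with $[v,v]=Q$. By unitary invariance we may take $v=(Q^{1/2},0)$. The last $N-m$ columns of $\mathbf Lv$ are independent complex Gaussian vectors with covariance $\eta(Q)/N$. The matrices $[X_iv,v]$ depend only on the upper left $m\times m$ corners of the $X_i$, which are independent of these columns. The probability that some corner has Hilbert–Schmidt norm at least $\delta$ is at most $Ce^{-cN\delta^2}$. Therefore
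$$\mathbb E\big[1_{v\in\mathcal S_\delta}e^{-\|\mathbf Lv\|^2}\big]\le\det\big(\eta(Q)/N\big)^{-(N-m)}\Big(1_{\|Q^\perp\|_2\ge\delta\tau}+Ce^{-cN\delta^2}\Big).$$
By (4.3), this is at most $C\det(Q/N)^{-(N-m)}e^{-cN\delta^2}$.

The image of $\pi^{-mN}dv$ under $v\mapsto Q$ is $c_m\det Q^{N-m}\,dQ\big/\prod_{j=1}^m(N-j)!$. The powers of $\det Q$ cancel, and $\int_{Q\succ0}e^{-y^2\operatorname{Tr}Q}dQ\le N^C$. Stirling's formula gives (4.2). $\square$

The factors $e^{-mN}$ and $e^{mN}$ match. This is a finite-$N$ form of the relation between capacity and the Fuglede–Kadison determinant found in [MS].

### §4.2 Approximate null vectors

Put $y_0=(\log N)^4/N$.

**Proposition 4.2.** *With overwhelming probability, for all $y\ge y_0$ and all vectors $w$,*
$$\operatorname{Tr}(\mathbf L^2+y^2)^{-1}\le CN/y, \tag{4.4}$$
$$\omega(w)\le Cy^{-3/2}\langle w,(\mathbf L^2+y^2)w\rangle. \tag{4.5}$$

*Proof.* We may assume $\|X_i\|\le3$, and then both bounds are trivial for $y\ge1$. It suffices to treat the $O(\log N)$ values $y=2^jy_0\le1$.

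**Step 1: Counting.** For $\delta=0$, the integral in (4.2) equals $\det(\mathbf L^2+y^2)^{-1}$. Lemma 4.1 and Markov's inequality give, with overwhelming probability,
$$\big|\log\det(\mathbf L^2+y^2)+mN\big|\le CNy. \tag{4.6}$$
Subtract this estimate at $y$ from the one at $2y$, and use $\log(1+3u)\ge u$ on $[0,1]$. This proves (4.4).

**Step 2: A typical vector.** Given $X$, let $\nu$ be the centered complex Gaussian measure with covariance $(\mathbf L^2+y^2)^{-1}$. Take $\delta=C_1\sqrt y$ with $C_1$ large. By (4.2), (4.6) and Markov's inequality, $\nu(\mathcal S_\delta)\le e^{-4Ny}$ with overwhelming probability.

**Step 3: Every vector.** Normalize $w$ by $\langle w,(\mathbf L^2+y^2)w\rangle=Ny$, so that $\|w\|^2\le N/y$. The translate of $\nu$ by $\pm w$ has a density of $L^2(\nu)$-norm $e^{Ny}$. By the Cauchy–Schwarz inequality, it gives $\mathcal S_\delta$ mass at most $e^{-Ny}$. By (4.4), the set $\{\|v\|^2\le CN/y\}$ has $\nu$-measure at least $1/2$.

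Hence there is a $v$ with $\|v\|^2\le CN/y$ such that none of $v$, $v+w$, $v-w$ lies in $\mathcal S_\delta$. The parallelogram identity gives
$$2\omega(w)\le\omega(v+w)+\omega(v-w)+2\omega(v)\le C\sqrt y\,N/y,$$
which is (4.5). $\square$

### §4.3 Resolvent bounds

**Proposition 4.3.** *Let $\mathbf D$ be a Hermitian pencil and $Z$ a Hermitian matrix, both of size $m$ and bounded uniformly in $N$. Fix a real $\varepsilon\ne0$ and put*
$$G=\big(\mathbf L+N^{-1/2}\mathbf D(X)+(Z+i\varepsilon)/N\big)^{-1}.$$
*Let $G'$ be another matrix of this form. Then*
$$\operatorname{Tr}(GEG'E)\prec N,\qquad\operatorname{Tr}(GE)\prec N^{1/2}.$$

*Proof.* **Step 1: Weighted norms.** Let $R=(\mathbf L^2+y_0^2)^{-1/4}$, and let $M$ be $E$ or $\mathbf D(X)$. Put $y_j=2^jy_0$. Let $\Pi_j$ be the spectral projection of $|\mathbf L|$ for $(y_{j-1},y_j]$, or for $[0,y_0]$ when $j=0$. Only $O(\log N)$ of these are nonzero. Proposition 4.2 gives
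$$\operatorname{rank}\Pi_j\le CNy_j,\qquad\|\Pi_jM\Pi_l\|\le C\sqrt{y_l}\quad(j\le l).$$
So $\Pi_jRMR\,\Pi_l$ has operator norm at most $Cy_j^{-1/2}$ and Hilbert–Schmidt norm at most $C\sqrt N$. Summing,
$$\|RMR\|\le\frac{C\sqrt N}{\log N},\qquad\|RMR\|_2\le C\sqrt N\log N. \tag{4.7}$$

**Step 2: Two resolvents.** We have $G_0:=(\mathbf L+iy_0)^{-1}=RUR$ with $U$ unitary. By (4.7) and a Neumann series,
$$G_1:=\big(\mathbf L+N^{-1/2}\mathbf D(X)+iy_0\big)^{-1}=R\,\Omega_1R,\qquad\|\Omega_1\|\le2.$$
Put $\Delta=iy_0-(Z+i\varepsilon)/N$. Then $G=G_1+G_1\Delta G_1+G_1\Delta G\Delta G_1$. Since $\|\Delta\|\le2y_0$, $\|R\|^2\le1/y_0$ and $\|G\|\le N/|\varepsilon|$, it follows that $G=R\,\Omega R$ with $\|\Omega\|\prec1$. The same holds for $G'$, so
$$|\operatorname{Tr}(GEG'E)|\le\|\Omega\|\,\|\Omega'\|\,\|RER\|_2^2\prec N.$$

**Step 3: One resolvent.** For $|s|=N^{-1/2}$, (4.7) gives
$$\log|\det(I+sEG_0)|=\operatorname{Re}\big(s\operatorname{Tr}EG_0\big)+O\big(|s|^2\|RER\|_2^2\big).$$
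By (4.1) and (4.6), the left side is at most $CNy_0$ with overwhelming probability. Taking $s\sqrt N=\pm1,\pm i$ yields $\operatorname{Tr}EG_0\prec N^{1/2}$.

Finally, $G-G_0=G(\Delta-N^{-1/2}\mathbf D(X))G_0$. By Hölder's inequality and (4.4), $\|R\Delta R\|_2\le\|\Delta\|(\operatorname{Tr}R^4)^{1/2}\prec1$. Hence
$$|\operatorname{Tr}E(G-G_0)|\le\|\Omega\|\,\|RER\|_2\,\big\|R(\Delta-N^{-1/2}\mathbf D(X))R\big\|_2\prec N^{1/2}.\qquad\square$$

### §4.4 The comparison theorem

Return to $L=\bigoplus L_{a(p)}$, and let $\mathbf L=\left(\begin{smallmatrix}0&L^*\\L&0\end{smallmatrix}\right)$ be its Hermitization. Label the blocks of the first half by $p$ and those of the second half by $\bar p$, with $a(\bar p)=\overline{a(p)}$ and $\bar{\bar p}=p$. Then for all $2k$ labels,
$$\mathbf L_{\bar pp}=L_{a(p)},\qquad\eta(Y)_{\bar p\bar q}=\sum_iL_{a(p),i}\,Y_{pq}\,L_{a(q),i}^* .$$
From now on, $\mathcal V$ is the space of matrices whose $(p,q)$ block is scalar if $a(p)=a(q)$ and zero otherwise. The map $\eta$ preserves $\mathcal V$. By Lemma 2.1, $\|\eta(Y)\|_2=\|Y\|_2$ only for $Y\in\mathcal V$. So $\mathbf L$ is admissible for some $\gamma>0$.

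**Theorem 4.4 (Comparison).** *Let $D_N$ be a pencil with blocks $(D_N)_{pq}\in\mathcal E_{a(p)a(q)}$, and let $Z_1,\dots,Z_d\in M_n(\mathbb C)$. These may depend on $N$ but are bounded. Fix $\varepsilon_1,\dots,\varepsilon_d>0$ and put*
$$Y_\alpha=L(X)+\frac{D_N(X)}{\sqrt N}+\frac{Z_\alpha}N,\qquad\widetilde Y_\alpha=\widetilde L+\frac{D_N(X')}{\sqrt N}+\frac{Z_\alpha}N .$$
*Let $h_\alpha=\log\det(Y_\alpha^*Y_\alpha+\varepsilon_\alpha^2N^{-2})$, and define $\widetilde h_\alpha$ in the same way. If $F\in C^2(\mathbb R^d)$ has bounded first and second derivatives, then*
$$\big|\mathbb EF(h)-\mathbb EF(\widetilde h)\big|\le C\,t\,(\log N)^C .$$

*Proof.* **Step 1: Covariances.** Each $W_a$ is a pencil evaluated at independent $N\times N$ GUE matrices. Since $\mathbb E\,W_aYW_b^*=\delta_{ab}\,n_a^{-1}\operatorname{Tr}(Y)\,I$, the Hermitization of $\bigoplus W_{a(p)}$ has covariance map $\eta^\flat(Y)=\eta(Y-Y^\perp)$.

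Let $\mathbf D$ be the Hermitization of $D_N$. Let $\mathbf H_0$ and $\mathbf H_1$ be the Hermitizations of $L(X)+N^{-1/2}D_N(X)$ and $\widetilde L+N^{-1/2}D_N(X')$, realized independently. Their covariance maps differ by
$$\dot\eta(Y)=t\big(\eta^\flat-\eta\big)(Y)-N^{-1/2}\sum_i\big(\mathbf L_iY\mathbf D_i+\mathbf D_iY\mathbf L_i\big).$$
The first term vanishes on $\mathcal V$, and by (3.1) so does the second. The map $\dot\eta$ is self-adjoint, preserves Hermitian matrices and has norm $O(t)$. Hence
$$\dot\eta(Y)=\sum_\mu c_\mu E_\mu\operatorname{Tr}(E_\mu Y),$$
with $c_\mu=O(t)$ and Hermitian orthonormal $E_\mu\perp\mathcal V$.

Let $\delta\mathbb E$ denote the expectation for $\mathbf H=\mathbf H_1$ minus that for $\mathbf H=\mathbf H_0$. For deterministic $M,M'$, Wick's rule gives
$$\delta\mathbb E\,\operatorname{Tr}(M\mathbf H)\operatorname{Tr}(M'\mathbf H)=\frac1N\sum_\mu c_\mu\operatorname{Tr}(ME_\mu M'E_\mu),$$
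$$\delta\mathbb E\,\operatorname{Tr}(M\mathbf HM'\mathbf H)=\frac1N\sum_\mu c_\mu\operatorname{Tr}(ME_\mu)\operatorname{Tr}(M'E_\mu).$$

**Step 2: Interpolation.** Put $\mathbf H_\theta=\sqrt{1-\theta}\,\mathbf H_0+\sqrt\theta\,\mathbf H_1$. In terms of all the underlying GUE matrices, $\mathbf H_\theta=\mathbf L_\theta+N^{-1/2}\mathbf D_\theta$. Here $\mathbf D_\theta$ is a bounded Hermitian pencil, and $\mathbf L_\theta$ has covariance map $(1-\theta t)\eta+\theta t\eta^\flat$. So $\mathbf L_\theta$ is admissible with the same $\gamma$.

Let $\mathbf Z_\alpha$ be the Hermitization of $Z_\alpha$. Consider the function
$$\mathbf H\mapsto\log\big|\det\big(\mathbf H+(\mathbf Z_\alpha+i\varepsilon_\alpha)/N\big)\big| ,$$
which equals $h_\alpha$ at $\mathbf H_0$ and $\widetilde h_\alpha$ at $\mathbf H_1$. With $G_\alpha$ the corresponding resolvent, its first two derivatives in a direction $M$ are $\operatorname{Re}\operatorname{Tr}G_\alpha M$ and $-\operatorname{Re}\operatorname{Tr}(G_\alpha M)^2$. Gaussian integration by parts and Step 1 give
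$$\Big|\frac d{d\theta}\mathbb EF\Big|\le\frac{Ct}N\sum_{\mu,G,G'}\mathbb E\Big(|\operatorname{Tr}(GE_\mu G'E_\mu)|+|\operatorname{Tr}GE_\mu|^2\Big),$$
where $G,G'$ range over the $G_\alpha$ and $G_\alpha^*$ at $\mathbf H_\theta$. By Proposition 4.3, the right side is at most $Ct(\log N)^C$. The exceptional event does not matter, because $\|G\|\le CN$ always. Integrate over $\theta$. $\square$

## §5 Proof of the main theorem

A random quantity depending on $N$ and $\rho$ is called **negligible** if it tends to $0$ in probability as $N\to\infty$ and then $\rho\to\infty$.

### §5.1 The diagonal blocks

Write $N\widetilde L_av^N_{a,j}=\xi^N_{a,j}v^N_{\bar a,j}$, with the $\xi^N_{a,j}$ ordered by modulus. This is the spectral decomposition if $a=\bar a$, and the singular value decomposition otherwise. Then
$$\Theta_{a,N}:=(N\widetilde L_a)^{-1}=\sum_j\frac{|v^N_{a,j}\rangle\langle v^N_{\bar a,j}|}{\xi^N_{a,j}} .$$
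Let $\Theta^\rho_{a,N}$ be the part of this sum with $|\xi^N_{a,j}|\le\rho$. Define the norm
$$|\!|\!|\Theta|\!|\!|=\|\Theta\|_2+\|\operatorname{Tr}_N\Theta\|_2 .$$

**Proposition 5.1.**

(i) *The points $\xi^N_{a,j}$ converge jointly in distribution to the points $\xi_{a,j}$.*

(ii) *With overwhelming probability, whenever $|\xi^N_{a,j}|,|\xi^N_{b,l}|\le N^{0.42}$,*
$$[v^N_{a,j},v^N_{b,l}]=\delta_{ab}\delta_{jl}\,I/n_a+O(N^{-0.29}).$$

(iii) *The quantity $|\!|\!|\Theta_{a,N}-\Theta^\rho_{a,N}|\!|\!|$ is negligible.*

*Proof.* (i) For a Hermitian DS pencil, the matrix semicircle has the standard semicircle law [K1, §5.3]; write $g_{\rm sc}$ for its Cauchy transform. By [HT, Theorem 5.7], the expected empirical Cauchy transform differs from $g_{\rm sc}(z)$ by
$$O\big(N^{-2}(1+|z|)^2(\operatorname{Im}z)^{-7}\big).$$
By Gaussian concentration, its fluctuation is $\prec N^{-1}(\operatorname{Im}z)^{-2}$. Apply this to $L_a$ or its Hermitization, and take a union bound over a net. It follows that $M=\sqrt{1-t}\,L_a(X)$ satisfies the hypotheses of Lemma A.2 with overwhelming probability.

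Condition on such an $X$. The matrices $\widetilde L_a$ for different pairs $\{a,\bar a\}$ are then independent, and Lemma A.2 gives (i).

(ii) The Hermitization $\widetilde{\mathbf L}$ of $\widetilde L$ comes from an admissible pencil. Placed in blocks of types $a$ and $b$, the two vectors lie in the spectral subspace $|\widetilde{\mathbf L}|\le N^{-0.58}$. By (4.5) and polarization, their Gram matrix is within $O(N^{-0.29})$ of $\mathcal V$. When $a=b$, its trace is $\delta_{jl}$.

(iii) Write $\xi_j=\xi^N_{a,j}$. The number of points with $|\xi_j|\le x$ has conditional expectation $O(x)$ for $1\le x\le N^{0.42}$, by Lemma A.2. For $x\ge Ny_0$ this number is $O(x)$ with overwhelming probability, by (4.4). Hence $\sum_{|\xi_j|>\rho}\xi_j^{-2}$ is negligible. This handles the Hilbert–Schmidt norm.

For the partial trace, put $q_j=[v^N_{a,j},v^N_{\bar a,j}]$ and $u=N^{0.4}$. Then
$$\sum_{|\xi_j|>\rho}\frac{q_j}{\xi_j}=\sum_j\frac{\xi_j\,q_j}{\xi_j^2+u^2}+\sum_jf(\xi_j)\,q_j,\qquad f(x)=\frac{1_{|x|>\rho}}x-\frac x{x^2+u^2}.$$

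The first sum on the right is a block of $N^{-1}\operatorname{Tr}_N\operatorname{Re}(\widetilde{\mathbf L}+iy)^{-1}$ with $y=u/N$. It has mean zero because $\widetilde{\mathbf L}$ and $-\widetilde{\mathbf L}$ have the same law. By the Gaussian Poincaré inequality and (4.4), its variance is at most
$$CN^{-3}y^{-2}\,\mathbb E\operatorname{Tr}(\widetilde{\mathbf L}^2+y^2)^{-1}\le CN^{-2}y^{-3}=CN^{-1/5}.$$

In the second sum, the terms with $|\xi_j|>N^{0.42}$ contribute $o(1)$, since $|f(x)|\le u^2/|x|^3$ there. For the remaining terms $\sum|f(\xi_j)|\prec1$, so by (ii) we may replace $q_j$ by $\delta_{a\bar a}I/n_a$.

It remains to bound $\sum_{|\xi_j|\le N^{0.42}}f(\xi_j)$ when $a=\bar a$. The function $f$ is odd, with $\int|f|=O(\log N)$ and $\int f^2=O(1/\rho)+o(1)$. By Lemma A.2(a), the conditional mean of this sum is $o(1)$. The squared sine kernel is integrable, so the conditional variance is at most $C\int f^2+o(1)$. $\square$

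### §5.2 The inverse of the comparison model

Put $\Theta_N=\bigoplus_p\Theta_{a(p),N}$ and $\boldsymbol\Gamma_N=\sqrt N\,D(X')$. Since $D$ is strictly triangular with $\ell$ levels,
$$\widetilde{\mathbf K}_N:=N^{-(\ell+1)/2}\widetilde H_N^{-1}=\sum_{h=1}^\ell(-1)^{h-1}N^{(h-\ell)/2}\,P_2^{-1}\Theta_N(\boldsymbol\Gamma_N\Theta_N)^{h-1}P_1^{-1}. \tag{5.1}$$

**Proposition 5.2.** *The limit in Definition 3.4 exists. If $A$ is Hermitian, then $\mathbf K_A$ is self-adjoint, and the ordered positive and negative eigenvalues of $\widetilde{\mathbf K}_N$ converge to those of $\mathbf K_A$, in distribution as square-summable sequences.*

*Proof.* **Step 1: Truncation.** For deterministic $\Theta_1,\dots,\Theta_h$ we have
$$\mathbb E\,\|\Theta_1\boldsymbol\Gamma_N\Theta_2\cdots\boldsymbol\Gamma_N\Theta_h\|_2^2\le C\prod_{i=1}^h|\!|\!|\Theta_i|\!|\!|^2, \tag{5.2}$$
uniformly over bounded pencils $D$. To see this, expand into $N\times N$ blocks and apply Wick's rule to the matrices $\sqrt NX_i'$, whose entries have variance $1$. Each pairing gives a product of traces, in which one block of each $\Theta_i$ and one of each $\Theta_i^*$ occurs. A trace of two or more blocks is bounded by the product of their Hilbert–Schmidt norms. A trace of a single block is an entry of a partial trace.

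Let $\mathbf K^\rho_N$ be the term $h=\ell$ of (5.1), with $\Theta_N$ replaced by its truncation at $\rho$. By Proposition 5.1, $|\!|\!|\Theta_N|\!|\!|$ is tight. Apply (5.2) conditionally on $\widetilde L$, and use multilinearity and Proposition 5.1(iii). This shows that $\|\widetilde{\mathbf K}_N-\mathbf K_N^\rho\|_2$ is negligible.

**Step 2: The truncated operator.** Given $\widetilde L$, the variables
$$\Gamma_N(F)_{jl}=\sqrt N\,\langle v^N_{\bar a,j}|F(X')|v^N_{b,l}\rangle,\qquad F\in\mathcal E_{ab},$$
are centered and jointly Gaussian, and $\Gamma_N(F^*)=\Gamma_N(F)^*$. For $F'\in\mathcal E_{a'b'}$, the covariance of $\Gamma_N(F)_{jl}$ and $\Gamma_N(F')_{j'l'}$ is
$$\sum_i\operatorname{Tr}\Big(F_i\,[v^N_{b,l},v^N_{b',l'}]\,F_i'^*\,[v^N_{\bar a',j'},v^N_{\bar a,j}]\Big).$$
By Proposition 5.1(ii), this converges to the covariance in (3.2). Hence $(\xi^N,\Gamma_N)\to(\xi,\Gamma)$ in finite-dimensional distributions, with $\Gamma$ independent of $\xi$.

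Proposition 5.1(ii) also gives isometries $\mathbb C^N\to\mathcal H$ that carry any fixed finite set of the $v^N_{a,j}$ to within $o(1)$ of the $v_{a,j}$. After conjugation by these isometries, $\mathbf K_N^\rho\to\mathbf K^\rho$ in distribution for the Hilbert–Schmidt norm, jointly for finitely many $\rho$.

**Step 3: Conclusion.** Steps 1 and 2 show that $\mathbf K^\rho$ is Cauchy in probability. If $A$ is Hermitian, then so is $\widetilde{\mathbf K}_N$ by Lemma 3.6, and therefore $\mathbf K_A$ is self-adjoint. The Hoffman–Wielandt inequality gives convergence of the eigenvalues. $\square$

**Lemma 5.3.** *Almost surely, $\mathbf K_A$ has infinite rank.*

*Proof.* This is clear for $\ell=1$. For $\ell\ge2$, Lemma 3.3 provides $p,q$ such that some product $(\phi_{\alpha_1}\cdots\phi_{\alpha_{\ell-1}})_{pq}$ is nonzero. Let $k(j,l)$ be the matrix of the $(p,q)$ block of $P_2\mathbf K_AP_1$ with respect to the vectors $v_{a(p),j}$ and $v_{\overline{a(q)},l}$.

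Fix $d$, and choose $d$ paths $(j^i_1,\dots,j^i_\ell)$ using $d\ell$ distinct positive integers. Condition on $\xi$ and on all entries $\Gamma(\cdot)_{jl}$ for which $\{j,l\}$ is not an edge of one of these paths. Each $k(j_1^i,j_\ell^{i'})$ is then a polynomial of degree at most $\ell-1$ in the finitely many remaining Gaussian variables, being a limit in probability of such polynomials.

Its part of degree $\ell-1$ comes from walks that use only the chosen edges. There is no such walk if $i\ne i'$. If $i=i'$, the only walk is the path itself, which contributes
$$\pm\sum_{\alpha_1,\dots,\alpha_{\ell-1}}(\phi_{\alpha_1}\cdots\phi_{\alpha_{\ell-1}})_{pq}\ \frac{\prod_{h<\ell}\Gamma(D_{\alpha_h})_{j^i_hj^i_{h+1}}}{\prod_{h\le\ell}\xi_{a_h,j^i_h}} .$$
Here the types $a_h$ are determined by the indices $\alpha_h$. By (3.2), the variables in this expression are independent standard complex Gaussians, so it is a nonzero polynomial.

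Thus $\det\big(k(j_1^i,j_\ell^{i'})\big)_{i,i'\le d}$ is a nonzero polynomial, and it is almost surely nonzero. Since $d$ is arbitrary, the rank is infinite. $\square$

### §5.3 Proof of Theorem A

Assume first that $A$ is Hermitian, and put $\zeta_j=N^{(\ell+1)/2}\lambda_j$.

**Step 1: Rescaling.** Let $T=\bigoplus_pN^{\operatorname{lev}(p)/2}I$. The objects
$$D_N=N^{1/2}\,TDT^{-1},\qquad J_1=N^{-\ell/2}\,TP_1^{-1},\qquad J_2=N^{1/2}P_2^{-1}T^{-1}$$
are bounded in $N$, and
$$Y(z):=TP_1^{-1}\big(H_N-zN^{-(\ell+1)/2}\big)P_2^{-1}T^{-1}=L(X)+\frac{D_N(X)}{\sqrt N}-\frac{zJ_1J_2}N .$$
Define $\widetilde Y(z)$ from $\widetilde H_N$ in the same way. Theorem 4.4 applies to
$$h(z,\varepsilon)=\log\det\big(Y(z)^*Y(z)+\varepsilon^2N^{-2}\big)$$
and its counterpart $\widetilde h(z,\varepsilon)$, for every fixed $\varepsilon>0$.

**Step 2: Removing $\varepsilon$.** Fix $z\notin\mathbb R$ and put $\Psi=(N\widetilde Y(0))^{-1}$. Expanding $\Psi$ as in (5.1) and using (5.2) with $D_N$, we see that $\|\Psi\|_2$ is tight. Moreover $J_2\Psi J_1=\widetilde{\mathbf K}_N$, so
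$$(N\widetilde Y(z))^{-1}=\Psi+z\,\Psi J_1(I-z\widetilde{\mathbf K}_N)^{-1}J_2\Psi .$$
Since $\widetilde{\mathbf K}_N$ is Hermitian, $\|(I-z\widetilde{\mathbf K}_N)^{-1}\|\le|z|/|\operatorname{Im}z|$. Therefore
$$0\le\widetilde h(z,\varepsilon)-\widetilde h(z,0)\le\varepsilon^2\,\|(N\widetilde Y(z))^{-1}\|_2^2$$
tends to $0$ in probability as $N\to\infty$ and then $\varepsilon\to0$. By Theorem 4.4, the same is true of
$$h(z,2\varepsilon)-h(z,\varepsilon)=\sum_j\log\frac{1+4u_j}{1+u_j}.$$
Here $u_j=\varepsilon^2/\sigma_j^2$, and the $\sigma_j$ are the singular values of $NY(z)$.

When this sum is less than $\log(5/2)$, every $u_j$ is less than $1$, and then $(1+u_j)^2\le1+4u_j$. On that event,
$$0\le h(z,\varepsilon)-h(z,0)\le h(z,2\varepsilon)-h(z,\varepsilon).$$
So $\varepsilon$ can be removed in both models. It follows that finitely many differences $h(z,0)-h(z',0)$, at nonreal points, have the same joint limit law as their counterparts whenever the latter converge.

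**Step 3: The point process.** For $x\in\mathbb R$ and $y>0$,
$$h(x+2iy,0)-h(x+iy,0)=\sum_jf_{x,y}(\zeta_j),\qquad f_{x,y}(\zeta)=\log\frac{(\zeta-x)^2+4y^2}{(\zeta-x)^2+y^2}.$$
The function $(1+\zeta^2)f_{x,y}(\zeta)$ is continuous and strictly positive on $\mathbb R\cup\{\infty\}$. By Proposition 5.2 and Step 2, these sums converge jointly in distribution to $\sum_jf_{x,y}(1/\kappa_j)$.

In particular, the random measures $\sum_j(1+\zeta_j^2)^{-1}\delta_{\zeta_j}$ on $\mathbb R\cup\{\infty\}$ are tight. The functions $(1+\zeta^2)f_{x,y}$ with rational $x,y$ separate finite measures, because $f_{x,y}/(2\pi y)$ is an approximate identity as $y\to0$. This identifies the limit and proves convergence of the point process.

By Lemma 5.3, the limit has infinitely many points, and it has no point at $0$. Hence $\min_j|\zeta_j|\to\|\mathbf K_A\|^{-1}$ in distribution.

For a non-Hermitian $A$, apply the above to its Hermitization. This pencil has the normal form $B\oplus B^*$ with $\ell$ levels, and its limit operator has off-diagonal blocks $\mathbf K_A$ and $\mathbf K_A^*$. $\square$

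### §5.4 Proof of Theorem B

By Theorem A, $N^{-1}\|H_N^{-1}\|$ is tight exactly when $\ell=1$, that is, when $A$ is LR-semisimple.

For $\ell=1$, Definition 3.4 gives an orthogonal sum
$$\mathbf K_A=\bigoplus_{\{a,\bar a\}}\ \bigoplus_j\ \xi_{a,j}^{-1}K_a .$$
Here $K_a$ is a deterministic Hermitian matrix, independent of $j$, acting on $\mathbb C^n\otimes\operatorname{span}_s\{e_{a,j,s},e_{\bar a,j,s}\}$. Each nonzero eigenvalue of $K_a$ contributes one dilate of $(\xi_{a,j})_j$. If $a\ne\bar a$, then $K_a$ exchanges the $a$ and $\bar a$ parts, so its spectrum is symmetric.

If $A$ is unsplittable, take $L_a=C^{1/2}AC^{1/2}$ and $P_1=P_2=C^{-1/2}$. The vectors $C^{1/2}v_{a,j}$ are orthogonal, with squared norm $n^{-1}\operatorname{Tr}C$. The limit points are therefore $n\xi_{a,j}/\operatorname{Tr}C$. They form a sine process of intensity $\frac1\pi\operatorname{Tr}C$. $\square$

This intensity is $n$ times the density of $S$ at $0$ computed in [K1].

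## §6 Discussion and open questions

**Remark 6.1 (Quiver interpretation).** The types are the vertices of a quiver whose arrow spaces are the $\mathcal E_{ab}$, and the matrices $\phi_\alpha$ form a nilpotent representation of it. Theorem A says that near zero, $H_N$ behaves as if the vertices and arrows carried independent Gaussian matrices, subject only to the adjoint relations. Only the longest paths that act nontrivially survive in the limit.

**Wigner matrices.** We expect Theorem A to hold for complex Wigner matrices. Our proof uses the Gaussian law in Lemma 4.1 and again in Theorem 4.4.

**Real symmetric matrices.** With GOE matrices, an unsplittable factor can also be equivalent to its transpose or to its complex conjugate. This suggests that all ten Altland–Zirnbauer classes occur in place of the two found here.

**Biased pencils.** Adding a constant term would cover arbitrary polynomials in GUE matrices, including the energies excluded in [GHW]. A factor can then sit at a soft edge or a cusp, and the off-diagonal blocks can have nonzero means between near-null vectors. We have not determined the resulting limits.

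## Appendix A. Tools from Gaussian ensembles

The first lemma is a form of the standard duality for characteristic polynomials; compare [LSZ].

**Lemma A.1.** *For $Z,A_1,\dots,A_r\in M_p(\mathbb C)$, and with $dU$ the Haar probability measure,*
$$\mathbb E\det\big(Z+A(X)\big)=N^{-pN}\prod_{j=0}^{p-1}\frac{(N+j)!}{j!}\int_{U(p)}e^{N\operatorname{Tr}ZU-\frac N2\sum_i\operatorname{Tr}(A_iU)^2}\,\frac{dU}{(\det U)^N}.$$

*Proof.* The determinant is the Berezin integral of $\exp\operatorname{Tr}(\bar\psi Z\psi+\sum\bar\psi A_i\psi X_i^T)$, where $\psi$ and $\bar\psi$ are Grassmann matrices of sizes $p\times N$ and $N\times p$. Averaging over $X$ gives the exponential in the statement, evaluated at $U=-\psi\bar\psi/N$.

The Berezin integral of an entire function $F(U)$ equals $N^{-pN}\det(\partial_U)^NF(0)$. Indeed, both sides are $(\det Z)^N$ for $F=e^{N\operatorname{Tr}ZU}$, and differentiating in $Z$ gives the general case.

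The functionals $\det(\partial_U)^NF(0)$ and $\int F(U)(\det U)^{-N}dU$ transform by the same character of $U(p)\times U(p)$. The only polynomials of that character are the multiples of $(\det U)^N$, so the functionals are proportional. Cayley's identity gives the constant:
$$\det(\partial_U)^N(\det U)^N=\prod_{j=0}^{p-1}\frac{(N+j)!}{j!}.\qquad\square$$

The second lemma follows the saddle point analyses of [J] and [BP]. We include the proof because we need uniformity in a growing window.

**Lemma A.2.** *Let $d$ be a fixed multiple of $N$, and let $t=N^{-1/10}$. Let $M$ be a deterministic $d\times d$ matrix with $\|M\|\le C$, and let $W$ be Gaussian with entries of variance $1/d$. Consider two cases:*

(a) *$M$ is Hermitian, $W$ is GUE, and $g$ is the Cauchy transform of the empirical eigenvalue distribution of $M$.*

(b) *$W$ is complex Ginibre, and $g$ is the Cauchy transform of the symmetrized singular value distribution of $M$.*

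*Suppose that $\sup_{\operatorname{Im}z\ge t/4}|g(z)-g_{\rm sc}(z)|\to0$. Then there are numbers $c_d\to1$ with the following property. In case (a), the eigenvalues of $d(M+\sqrt tW)$ are determinantal with a kernel*
$$\frac{\sin c_d(x-y)}{\pi(x-y)}+O\big((dt)^{-1/2}\big),\qquad|x|,|y|\le(dt)^{1/2}.$$
*In case (b), the squared singular values of $d(M+\sqrt tW)$ are determinantal with a kernel*
$$\int_0^{c_d}J_0(2\sqrt{ux})J_0(2\sqrt{uy})\,du+O\big((dt)^{-1/2}\big),\qquad0\le x,y\le dt .$$

*Proof.* (a) Let $\mu_j$ be the eigenvalues of $M$, and put $\varphi(w)=\frac{w^2}{2t}+\frac1d\sum\log(w-\mu_j)$. The formula of Brézin–Hikami and Johansson [BH, J] gives the kernel, up to conjugation, as
$$\frac1{(2\pi i)^2t}\int dw\oint dz\ \frac{e^{d(\varphi(w)-\varphi(z))}\,e^{(zx-wy)/t}}{w-z}.$$
Here $z$ encircles the $\mu_j$, and $w$ runs up a vertical line outside that contour.

By Rouché's theorem, $\varphi'(w)=w/t+g(w)$ has a zero $w_0=t(i+o(1))$. By Cauchy's estimate, $\varphi''=(1+o(1))/t$ on $\operatorname{Im}w\ge t/2$. Move $z$ to the horizontal lines through $w_0$ and $\bar w_0$, and move $w$ to the vertical line through these points. The pole at $z=w$ contributes
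$$\frac1{2\pi it}\int_{\bar w_0}^{w_0}e^{w(x-y)/t}dw .$$
After conjugating the kernel by $e^{x\operatorname{Re}w_0/t}$, this is the stated main term, with $c_d=\operatorname{Im}w_0/t$.

On the upper halves of the new contours,
$$\operatorname{Re}\big(\varphi(w)-\varphi(z)\big)\le-\frac ct\big(|w-w_0|^2+|z-w_0|^2\big),$$
and symmetrically on the lower halves. For $\operatorname{Im}w\ge t/2$ this follows from the estimate on $\varphi''$. It extends to smaller $\operatorname{Im}w$ because $\operatorname{Re}\varphi$ is a concave function of $(\operatorname{Im}w)^2$ on vertical lines. The remaining exponential has modulus at most $e^{|x||\operatorname{Re}(z-w_0)|/t}$. The double integral is therefore $O(t^{-1}\sqrt{t/d})=O((dt)^{-1/2})$.

(b) Let $\mu_j$ be the eigenvalues of $M^*M$, and put $\varphi(u)=-\frac ut+\frac1d\sum\log(u+\mu_j)$. Up to conjugation, the kernel is [BP, FL]
$$\frac1{2\pi it^2}\int_0^\infty du\oint dz\ \frac{e^{d(\varphi(u)-\varphi(z))}\,J_0(2\sqrt{zx}/t)\,J_0(2\sqrt{uy}/t)}{u-z},$$
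where $z$ encircles the points $-\mu_j$ but not $u$.

We have $\varphi'(u)=-1/t+ig(i\sqrt u)/\sqrt u$. So the concave function $\varphi$ attains its maximum on $(0,\infty)$ at $u_0=c_dt^2$ with $c_d\to1$, and $\varphi''\le-ct^{-3}$ on $[t^2/2,2t^2]$.

Move $z$ to the segment $\operatorname{Re}z=u_0$, $|\operatorname{Im}z|\le2(C^2+1)$, continued by two horizontal half-lines to the left. The pole at $z=u$, for $u<u_0$, gives the stated main term.

For $z=u_0+iv$ with $|v|\le u_0$, we have
$$\operatorname{Re}\varphi(z)-\varphi(u_0)\ge cv^2/t^3,\qquad|J_0(2\sqrt{zx}/t)|\le e^{C\sqrt x\,|v|/t^2}.$$
This part of the double integral is $O(t^{-2}\sqrt{t^3/d})=O((dt)^{-1/2})$.

On the rest of the segment $\operatorname{Re}\varphi$ increases with $|v|$, so we gain a factor $e^{-cdt}$. On the half-lines we gain $2^{-d}e^{d(\operatorname{Re}z-u_0)/t}$. Both gains dominate the bound $e^{2\sqrt{|z|x}/t}$ for the Bessel function. $\square$
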